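\documentclass[reqno,a4paper,12pt]{amsart}
\title{On the Thom problem in complex dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bu}{\mathbf{u}}

\begin{document}
\begin{abstract}
We determine which simply connected smooth 4-manifolds embed into $\CP^3$ in a given degree. As an application, we solve the Thom problem in $\CP^3$ for all odd degrees: the least second Betti number is asymptotically one third of that of the algebraic surface. For even degrees, we prove that the problem is equivalent to the $11/8$-conjecture. Both results come from an embedding criterion that holds in every closed simply connected 6-manifold with torsion-free homology.
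\end{abstract}
\maketitle

\section{Introduction}
\label{sec1}
A smooth algebraic curve in $\CP^2$ has the least genus among the smooth surfaces homologous to it~\cite{KM}. Among locally flat surfaces, this is false~\cite{Ru,LW}. Baader, Feller, Lewark and Liechti~\cite{BFLL} measured the corresponding gap for large torus knots, whose topological slice genus they showed to be less than $3/4$ of the smooth one; the constant was later lowered to $14/27$~\cite{BBL}. The ambient surgeries behind these results cannot be performed smoothly in dimension four. One complex dimension higher they can, and so the same mechanism bears on the smooth problem itself.

Let $V_d\subset\CP^3$ be a smooth algebraic surface of degree $d$. It is simply connected, with second Betti number and signature
\[
b_2(V_d)=d^3-4d^2+6d-2,\qquad \sigma_d=\tfrac13\,d(4-d^2).
\]
The Thom problem in $\CP^3$ asks for the least second Betti number $\beta(d)$ of a smooth simply connected 4-manifold of degree $d$, i.e.~homologous to $V_d$. Ruberman, Slapar and Strle~\cite{RSS} proved that $V_d$ attains the minimum if and only if $d\leq4$. Adapting the method of~\cite{BFLL}, they reached about three quarters of $b_2(V_d)$ for large~$d$. As far as we know, $\beta(d)$ has not been determined for any $d\geq 5$. The purpose of this paper is to find all the simply connected 4-manifolds that occur in degree $d$.

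\begin{theorem}\label{T1}
Let $M$ be a closed oriented smooth 4-manifold with $H_1(M)=0$, and let $d\geq1$. Then $M$ embeds smoothly into $\CP^3$ with degree $d$ if and only if
\[
\sigma(M)=\sigma_d,\qquad b_2^+(M)\geq1,\qquad M\text{ is spin}\iff d\text{ is even}.
\]
\end{theorem}

These are the restrictions imposed by characteristic classes (compare~\cite{RSS}); the point is that there are no others. For instance, the homology class of the quintic contains $\CP^2$ blown up at $36$ points, and that of the sextic contains the connected sum of four K3 surfaces. In degree zero, the manifolds that occur are the spin manifolds of signature zero, which embed even into $\mathbb{R}^6$ by a theorem of Cappell and Shaneson~\cite{CS2}.

Recall that the $11/8$-conjecture, which we consider for closed simply connected smooth spin 4-manifolds, predicts that $b_2\geq\frac{11}{8}|\sigma|$.

\begin{theorem}\label{T2}\leavevmode
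\begin{enumerate}
\item[(a)] For odd $d\geq3$, we have $\beta(d)=\frac13\,d(d^2-4)+2$.
\item[(b)] For even $d\geq4$, we have
\[
\tfrac{5}{12}\,d(d^2-4)+2\;\leq\;\beta(d)\;\leq\;\tfrac{11}{24}\,d(d^2-4).
\]
If the $11/8$-conjecture is true, the upper bound is attained for all such $d$. If it is false, the upper bound is attained for only finitely many.
\item[(c)] For locally flat simply connected 4-manifolds of degree $d\geq 2$, the least second Betti number is $\frac13\,d(d^2-4)+2$, whatever the parity of~$d$.
\end{enumerate}
\end{theorem}

Thus we do not compute $\beta(d)$ for even $d\geq 6$, but show that doing so for all these $d$ would decide the $11/8$-conjecture. In contrast to the situation in $\CP^2$, the smooth and the locally flat minimum agree in all odd degrees. They differ in all even degrees $d\geq4$.

Both theorems rest on a general criterion. Let $X$ be a closed oriented smooth simply connected 6-manifold with torsion-free homology, let $x\in H^2(X)$ be primitive, and let $d\geq 1$. Identifying $H^6(X)$ with $\Z$, set
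\[
s(u)=\frac{u}{3}\,p_1(X)x+\frac{u(u^2-3d^2)}{6}\,x^3 .
\]

\begin{theorem}\label{T3}
Let $M$ be a closed oriented smooth 4-manifold with $H_1(M)=0$, and let $\varphi\colon H^2(X)\to H^2(M)$ be split injective. There is a smooth embedding of $M$ into $X$ that is dual to $dx$ and induces $\varphi$ if and only if
\begin{enumerate}
\item[(i)] $\varphi(y)\cdot\varphi(y')=dxyy'$ for all $y,y'\in H^2(X)$,
\item[(ii)] $w_2(M)\equiv\varphi(w_2(X)+dx)$ modulo $2$,
\item[(iii)] $\sigma(M)=s(d)$,
\item[(iv)] $|s(d-2j)|\leq b_2(M)+b_3(X)-2b_2(X)$ for all $0<j<d$ such that $d/\gcd(j,d)$ is a prime power.
\end{enumerate}
\end{theorem}

Inequalities of type (iv) go back to Rokhlin~\cite{Ro} for surfaces and to Thomas and Wood~\cite{TW} in higher dimensions. Our contribution is their sufficiency. We first embed $M$ into a connected sum of $X$ with copies of $S^3\times S^3$, and then remove these summands by a local-to-global study of a form over $\Z[\Z/d]$. This plan is borrowed from work of Lee and Wilczy\'nski~\cite{LW} and of Hambleton and Kreck~\cite{HK} in dimension four. The surgeries are homology surgeries in the sense of Cappell and Shaneson~\cite{CS1}. Closely related theories of surgery in codimension two are due to Matsumoto~\cite{Ma} and to Freedman~\cite{Fr1}, who showed that hypersurfaces of odd complex dimension greater than one need not be minimal.

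The tool that removes the summands is developed in Section~\ref{sec2}. Theorem~\ref{T3} is proved in Section~\ref{sec3}, along with an application to projective threefolds. Theorems~\ref{T1} and~\ref{T2} come last, in Section~\ref{sec4}, since they depend on it.

\section{Construction of destabilising spheres}
\label{sec2}
We begin with some conventions. Manifolds are smooth, compact and oriented unless we say otherwise, the 4-manifolds called $M$ are connected, and homology has integer coefficients by default. Let $G$ be the cyclic group of order $d$, with generator $t$. The ring $\Lambda=\Z[G]$ has the involution $\overline{t}=t^{-1}$, the augmentation $\eps\colon\Lambda\to\Z$ and the augmentation ideal $I$. A \emph{prime power root} is a $d$-th root of unity $\zeta\neq1$ of prime power order. Given a 6-manifold $C$ and a homomorphism $\pi_1(C)\to G$, every $d$-th root of unity $\zeta$ defines a complex local system of rank one on $C$. We write $b_3(C;\zeta)$ for the dimension of $H_3(C;\zeta)$, and $\sigma(C;\zeta)$ for the signature of $i$ times its intersection form.

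Let $Z$ be a closed simply connected 6-manifold with torsion-free homology. By the \emph{data} of $Z$ we mean the group $H^2(Z)$, together with its cubic form, the class $w_2(Z)$ and the linear form $y\mapsto p_1(Z)y$. Wall~\cite{Wa1} and Jupp~\cite{Ju} proved that if two such manifolds have the same third Betti number, then every isomorphism of their data is induced by an orientation-preserving diffeomorphism.

\begin{prop}\label{maintool}
Let $Z=N\cup_P C$ be a closed simply connected 6-manifold with torsion-free homology, split along an oriented circle bundle $P$. Suppose that $\pi_1(C)=G$, that the fibre of $P$ represents $t$, and that $\pi_3(C)\to H_3(Z)$ is onto. Let $0\leq 2k\leq b_3(Z)$, and assume that
\[
b_3(C;\zeta)-|\sigma(C;\zeta)|\geq 2k
\]
for all prime power roots $\zeta$. Then $k$ surgeries in the interior of $C$ turn $Z$ into a simply connected manifold $Z'$ with torsion-free homology, with the same data as $Z$, and with $b_3(Z')=b_3(Z)-2k$.
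\end{prop}

Since the surgeries avoid $N$, any submanifold contained in $N$ survives in~$Z'$. Here is a typical use.

\begin{example}\label{quintic}
Let $M$ be $\CP^2$ blown up at $36$ points, and let $d=5$. The construction of Section~\ref{sec3} places $M$ with degree five in $Z=\CP^3\#k(S^3\times S^3)$, for some $k$ over which we have no control. For the four non-trivial fifth roots of unity, the exterior $C$ of $M$ has
\[
b_3(C;\zeta)=35+2k,\qquad \sigma(C;\zeta)\in\{\pm11,\pm29\}.
\]
Since $29\leq 35$, Proposition~\ref{maintool} removes all $k$ summands, and $Z'$ is diffeomorphic to $\CP^3$. So the class of the quintic, which has $b_2=53$, contains a smooth 4-manifold with $b_2=37$.
\end{example}

The proof of Proposition~\ref{maintool} is mostly algebra. Let $F$ be a finitely generated free $\Lambda$-module with a sesquilinear form $Q$, antilinear in the first argument, and set
\[
\lambda(v,w)=Q(v,w)-\overline{Q(w,v)}.
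\]
For $k$-tuples $\be,\bff$ of elements of $F$, written as rows, we denote by $Q(\be,\bff)$ and $\lambda(\be,\bff)$ the resulting $k\times k$ matrices. A square matrix is called \emph{even} if it is of the form $S+S^*$, where $S^*$ is the conjugate transpose of $S$. Observe that $Q(\bu,\bu)$ is even if and only if $\lambda(\bu,\bu)=0$ and, in each diagonal entry $Q(u_i,u_i)$, the elements of $G$ of order at most two have even coefficients. In the next two lemmas, we fix tuples $\be$ and $\bff$ such that
\begin{equation}\label{start}
\eps Q(\be,\be)\text{ is even},\qquad \eps\lambda(\be,\bff)\text{ is the identity matrix}.
\end{equation}
For a prime $p$ dividing $d$, let $R_p$ be the direct factor of $\Z_p[G]$ on which the elements of $G$ of order prime to $p$ act trivially. It is the $p$-adic group ring of a cyclic $p$-group.

\begin{lemma}\label{local}
For every prime $p$ dividing $d$, there is a tuple $\be_p$ in $F\otimes_\Lambda R_p$, congruent to $\be$ modulo $I$, such that $Q(\be_p,\be_p)$ is even and $\lambda(\be_p,\bff)$ is invertible.
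\end{lemma}
\begin{proof}
The powers of the ideal $IR_p$ tend to zero in the $p$-adic topology. In particular, a matrix over $R_p$ that is congruent to the identity modulo $I$ is invertible. By~\eqref{start}, $Q(\be,\be)$ is the sum of an even matrix and a matrix $A_0$ with entries in $I$. We look for $\be_p=\be+\bff A$, where $A$ has entries in $IR_p$. Since $A^*Q(\bff,\be)+Q(\bff,\be)^*A$ is even, $Q(\be_p,\be_p)$ differs by an even matrix from
\[
A_0+\lambda(\be,\bff)A+A^*Q(\bff,\bff)A.
\]
So it suffices to find a fixed point of the map
\[
A\longmapsto-\lambda(\be,\bff)^{-1}\bigl(A_0+A^*Q(\bff,\bff)A\bigr)
\]
on matrices with entries in $IR_p$. If two such matrices agree modulo $I^n$, their images agree modulo $I^{n+1}$. Hence the iterates of the zero matrix converge to a fixed point. Finally, $\lambda(\be_p,\bff)$ is congruent to the identity modulo $I$.
\end{proof}

For a divisor $q$ of $d$, let $\zeta_q$ be a root of unity of order $q$ and $F_q=F\otimes_\Lambda\Q(\zeta_q)$. Then $F\otimes\Q$ is the orthogonal sum of the spaces $F_q$. We write $\bu(q)$ for the component of a tuple $\bu$ in $F_q$, and $W_q$ for the quotient of $F_q$ by the radical of $\lambda$.

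If $q>1$ is a power of $p$, then $\Q(\zeta_q)\otimes\Q_p$ is a field, and $\be_p$ has a component $\be_p(q)$ in $F_q\otimes\Q_p$. By Lemma~\ref{local}, its image in $W_q\otimes\Q_p$ is a basis of a totally isotropic subspace of dimension $k$.

\begin{lemma}\label{global}
Suppose that for every prime power $q>1$ dividing $d$, the space $W_q$ has a totally isotropic subspace of dimension $k$. Then there is a tuple $\bu$ in $F$, congruent to $\be$ modulo $IF$, such that $Q(\bu,\bu)$ is even.
\end{lemma}
\begin{proof}
We prescribe the components of $\bu$ separately. Set $\bu(1)=\be(1)$, and set $\bu(q)=0$ whenever $q$ has two distinct prime factors.

Now let $q>1$ be a power of $p$. The isometry group $U$ of $W_q$ is a unitary group, or a symplectic group if $q=2$. It is a connected algebraic group over $\Q$, and the Cayley transform identifies a Zariski open subset of $U$ with one of its Lie algebra. Therefore $U(\Q)$ is dense in $U(\Q_p)$. Choose a basis of a $k$-dimensional totally isotropic subspace of $W_q$. By Witt's theorem, some element of $U(\Q_p)$ carries it to the image of $\be_p(q)$. Approximating this element rationally, and splitting $F_q$ into $W_q$ and the radical, we obtain a tuple $\bu(q)$ in $F_q$ on which $\lambda$ vanishes, and which is $p$-adically as close to $\be_p(q)$ as we wish.

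Multiplication by an integer that is $p$-adically close to $1$ preserves both properties. By the Chinese remainder theorem, we may thus also arrange that $\bu(q)$ is integral at all primes not dividing $d$, and $l$-adically as small as we wish for all prime divisors $l\neq p$ of $d$.

Let us check that the resulting tuple $\bu$ lies in $F$. At a prime $l$ not dividing $d$, the ring $\Z_l[G]$ is the product of the rings $\Z[\zeta_q]\otimes\Z_l$, and every component of $\bu$ is integral. At a prime $p$ dividing $d$, the tuple $\bu$ is close to $\be_p$, regarded as a tuple in the direct summand $F\otimes_\Lambda R_p$ of $F\otimes\Z_p$. Since $F\otimes\Z_p$ is open in $F\otimes\Q_p$, the tuple $\bu$ is integral at $p$ as well.

From $\bu(1)=\be(1)$ we get that $\bu-\be$ lies in $IF$. We have $\lambda(\bu,\bu)=0$, since this holds in each component. It remains to consider the coefficients of the elements of order at most two in $Q(u_i,u_i)$. If $d$ is even, they are even because $\bu$ is $2$-adically close to $\be_2$. If $d$ is odd, only the coefficient of $1$ is concerned. As $Q(u_i,u_i)$ is fixed by the involution, this coefficient has the parity of $\eps Q(u_i,u_i)=\eps Q(e_i,e_i)$, which is even.
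\end{proof}

\begin{proof}[Proof of Proposition~\ref{maintool}]
Choose based immersed 3-spheres
\[
e_1,\dots,e_k,\ f_1,\dots,f_k
\]
in $C$ whose classes are part of a symplectic basis of $H_3(Z)$. After adding a local double point where necessary, each $e_i$ has an even number of double points. Complete this list to a finite family of immersed spheres generating $H_3(C;\Lambda)$; this is possible by the Hurewicz theorem for the universal cover. Let $F$ be the free $\Lambda$-module on this family.

Let $Q$ be the upper triangular form whose entries above the diagonal are the equivariant intersection numbers, and whose diagonal entries represent the self-intersection numbers. By~\cite[Theorem~5.2]{Wa2}, every $v\in F$ is represented by an immersion whose self-intersection number is the class of $Q(v,v)$ in $\Lambda/\{a+\overline a\}$, and $\lambda$ is the equivariant intersection form. Moreover, a tuple $\bu$ for which $Q(\bu,\bu)$ is even can be represented by disjointly embedded spheres. The form $\eps\lambda$ is pulled back from the intersection form of $Z$, so~\eqref{start} holds.

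We verify the hypothesis of Lemma~\ref{global}. Let $q>1$ be a power of $p$ dividing $d$, and let $\mathcal O=\Z[\zeta_q,1/p]$. Since $1-\zeta_q$ is a unit of $\mathcal O$, the fibre of $P$ is acyclic with coefficients in $\mathcal O$, and hence so is $P$. By Poincar\'e duality, the intersection form on $H_3(C;\mathcal O)$ modulo torsion is unimodular. In particular, $W_q=H_3(C;\Q(\zeta_q))$. Its dimension $r$ is at least $2k$.

If $q=2$, then $W_q$ is symplectic, and we are done. Otherwise, multiplication by the unit $\zeta_q-\zeta_q^{-1}$ of $\mathcal O$ turns $\lambda$ into a Hermitian form. By the Hasse principle for Hermitian forms~\cite[Chapter~10]{Sc}, it has a totally isotropic subspace of dimension $k$ provided that it has one at every place of the real subfield of $\Q(\zeta_q)$. There are three kinds of places.
\begin{itemize}
\item A real place corresponds to a root of unity $\zeta$ of order $q$. The Witt index there is $(r-|\sigma(C;\zeta)|)/2\geq k$.
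\item At the place above $p$, the subspace is provided by Lemma~\ref{local}.
\item Every other place is split or unramified in $\Q(\zeta_q)$, and the form has a unimodular lattice there. Its anisotropic part then has dimension at most one, so that its Witt index is $\lfloor r/2\rfloor\geq k$.
\end{itemize}

Lemma~\ref{global} now yields $k$ disjointly embedded 3-spheres in $C$ that are homologous in $Z$ to $e_1,\dots,e_k$. Their normal bundles are trivial, because $\pi_2(SO(3))=0$. Surgery on them produces a simply connected manifold $Z'$. Since the spheres have dual classes in $H_3(Z)$, the group $H_2$ is unchanged and $b_3$ drops by $2k$. The second cohomology of the trace of the surgeries restricts isomorphically to both ends, and so $Z$ and $Z'$ have the same data.
\end{proof}

\begin{remark}
The tuple $\bu$ takes the place of the Alexander-trivial subgroups of~\cite{BFLL}. In dimension four, Freedman's theorem requires the form to be unimodular over the group ring. Here, dual classes are needed only after augmentation. This is the reason why weak approximation suffices, and why roots of unity whose order is not a prime power play no role.
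\end{remark}

\section{Submanifolds of simply connected 6-manifolds}
\label{sec3}
In this section, we prove Theorem~\ref{T3}. Let $K$ be the Eilenberg--MacLane space $K(H_2(X),2)$, a product of copies of $\CP^\infty$, and identify $H^2(K)$ with $H^2(X)$. Let $L$ be the complex line bundle over $K$ with $c_1(L)=dx$, and let $E$ be its circle bundle. Since $x$ is primitive, $\pi_1(E)=G$ is generated by the fibre, and $\pi_i(E)=0$ for $i\geq3$. As the fibre is acyclic, $H_*(E;\zeta)=0$ for every $d$-th root of unity $\zeta\neq1$.

For a manifold $B$ with a map to $K$, we denote by $D(B)$ and $S(B)$ the disc and circle bundle of $L$ over $B$. The latter has a tautological map to $E$, and $H_*(S(B);\zeta)=0$ for the same reason as above.

A submanifold $V\subset X$ dual to $dx$ is the transverse zero set of a section of $L$. It therefore gives a decomposition $X=D(V)\cup C_V$, in which the map $C_V\to K$ lifts to $E$, extending the tautological map on $S(V)$. The first lemma concerns arbitrary decompositions of this kind.

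\begin{lemma}\label{homology}
Let $M\to K$ be a map from a closed 4-manifold with $H_1(M)=0$ that is onto on $H_2$. Let $Z=D(M)\cup C$ be a closed 6-manifold, and suppose that the tautological map on $S(M)$ extends to a map $C\to E$. Then the following hold.
\begin{enumerate}
\item[(a)] The induced map $Z\to K$ is an isomorphism on $H_1$ and $H_2$ if and only if $C\to E$ is.
\item[(b)] The map $H_3(C)\to H_3(Z)$ is onto, and its kernel maps onto $H_3(E)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replace $K$ by the disc bundle of $L$. The Thom isomorphism identifies the map $H_i(Z,C)\to H_i(K,E)$ with $H_{i-2}(M)\to H_{i-2}(K)$. So it is an isomorphism for $i\leq3$ and onto for $i=4$, and both groups vanish for $i=3$. Statement~(a) follows by comparing the exact sequences of the two pairs. For~(b), use that $H_3(Z,C)=0$, and that the composition $H_4(Z,C)\to H_4(K,E)\to H_3(E)$ is onto because $H_3(K)=0$.
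\end{proof}

The next computation is classical; compare~\cite{TW}.

\begin{lemma}\label{signature}
Let $V\subset X$ be dual to $dx$. Then $V$ satisfies conditions (i)--(iii) of Theorem~\ref{T3}, with $\varphi$ the restriction map. For $0<j<d$ and $\zeta=e^{2\pi ij/d}$, we have $|\sigma(C_V;\zeta)|=|s(d-2j)|$.
\end{lemma}
\begin{proof}
The first statement follows from $TX|_V=TV\oplus L$ and the signature theorem. For the second, consider the $d$-fold cyclic cover of $X$ branched along $V$. The group $H_3(C_V;\zeta)$ is an eigenspace of the deck transformation in its third homology. The fixed set of $t^r$, for $0<r<d$, is $V$, with a normal bundle of Euler class $x$. By the $G$-signature theorem~\cite{AS}, the equivariant signature of $t^r$ is, up to a sign that does not depend on $r$,
\[
\bigl\langle\coth(x+\pi ir/d)\,(1+p_1(V)/3),[V]\bigr\rangle .
\]
The identity has equivariant signature zero. Now we apply Fourier inversion, using the formula
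\[
\frac1d\sum_{r=0}^{d-1}\zeta^{-r}\coth(z+\pi ir/d)=\frac{e^{-uz}}{\sinh dz},\qquad u=d-2j .
\]
Only the even part in $z$ contributes on $V$, and the term with $r=0$ is odd in $z$. Hence, up to sign, $\sigma(C_V;\zeta)$ equals
\[
\Bigl\langle\frac{\sinh ux}{\sinh dx}\,(1+p_1(V)/3),[V]\Bigr\rangle
=\frac ud\,s(d)+\frac{u(u^2-d^2)}{6}\,x^3=s(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}, necessity]
Suppose that $M$ is embedded with exterior $C$. Conditions (i)--(iii) hold by Lemma~\ref{signature}. Since $\varphi$ is split injective, $H_2(M)\to H_2(X)$ is onto, and Lemma~\ref{homology} gives $H_i(E,C)=0$ for $i\leq3$.

Let $\zeta$ be a prime power root, of order a power of $p$. Take the chain complex of $(E,C)$ with twisted coefficients in the localisation of $\Z[\zeta]$ at the prime ideal $(1-\zeta)$. Its reduction modulo that ideal is the untwisted complex with coefficients in $\Z/p$, which is exact in degrees at most three. By Nakayama's lemma, $H_i(E,C;\zeta)=0$ for $i\leq3$. Therefore $H_i(C;\zeta)=0$ for $i\leq2$. As the boundary of $C$ is acyclic, Poincar\'e duality gives the same for $i\geq4$. It follows that
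\[
|\sigma(C;\zeta)|\leq b_3(C;\zeta)=-\chi(C)=b_2(M)+b_3(X)-2b_2(X),
\]
which is condition~(iv) by Lemma~\ref{signature}.
\end{proof}

For the converse, we need a bordism from $M$ to some submanifold of $X$. Choose a complex line bundle $L'$ over $K$ with $c_1(L')\equiv w_2(X)$ modulo $2$. Let $\Omega$ be the bordism group of closed 4-manifolds $Y$ with a map to $K$ and a spin structure on $TY\oplus L\oplus L'$.

\begin{lemma}\label{bordism}
A class in $\Omega$ is determined by its signature and its image in $H_4(K)$.
\end{lemma}
\begin{proof}
These invariants detect $\Omega\otimes\Q$, so it is enough to show that $\Omega$ is torsion-free. Let $w=w_2(L\oplus L')$.

If $w=0$, then $\Omega=\Omega_4^{\mathrm{Spin}}(K)$. In the Atiyah--Hirzebruch spectral sequence, the only torsion in total degree four is $H_2(K;\Z/2)$. It is killed by the differential dual to $Sq^2\colon H^2(K;\Z/2)\to H^4(K;\Z/2)$, since this map is injective. What remains is $\Omega_4^{\mathrm{Spin}}=\Z$ and a subgroup of $H_4(K)$.

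If $w\neq0$, lift $w$ to a primitive class, and write $K=\CP^\infty\times K'$ accordingly. Then $\Omega=\Omega_4^{\mathrm{Spin}^c}(K')$. The coefficient groups in degrees $0,\dots,4$ are $\Z,0,\Z,0,\Z^2$, and the homology of $K'$ is free and concentrated in even degrees. Hence $\Omega$ is torsion-free in this case, too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}, sufficiency]
Realise $\varphi$ by a map $M\to K$, which is onto on $H_2$. By~(ii), it defines a class in $\Omega$. Choose any submanifold $V\subset X$ dual to $dx$. A spin structure on $TX\oplus L'$ makes $V$ a class in $\Omega$ as well. By (i), (iii) and Lemmas~\ref{signature} and~\ref{bordism}, there is a bordism $B$ from $V$ to $M$.

The manifold $C_V\cup_{S(V)}S(B)$ has boundary $S(M)$. It has a map to $E$, and a spin structure on the sum of its tangent bundle with $L'$. By surgery below the middle dimension in its interior, preserving this structure~\cite[Section~3]{Kr}, we turn it into a connected manifold $C$ for which $C\to E$ is an isomorphism on $\pi_1$ and $\pi_2$. Since $\pi_3(E)=0$, this map is 3-connected. Set
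\[
Z=D(M)\cup_{S(M)}C .
\]
We check that Proposition~\ref{maintool} applies to this decomposition.

\emph{The data of $Z$.} The group $\pi_1(C)=G$ is generated by the fibre of $S(M)$, so $Z$ is simply connected by van Kampen's theorem. By Lemma~\ref{homology}(a), the map $Z\to K$ is an isomorphism on $H_2$. In particular, the homology of $Z$ is torsion-free. Gluing $D(B)$ and the traces of the surgeries to $X\times[0,1]$ gives a bordism over $K$ from $X$ to $Z$, and $TZ\oplus L'$ is spin. Hence $Z$ and $X$ have the same data. After taking the connected sum of $C$ with copies of $S^3\times S^3$, we may assume that
\[
b_3(Z)=b_3(X)+2k,\qquad k\geq0 .
\]

\emph{Spherical classes.} By Lemma~\ref{homology}(b), every class in $H_3(Z)$ comes from a class in $H_3(C)$ that vanishes in $H_3(E)$, that is, from the boundary of a class in $H_4(E,C)$. The relative Hurewicz map $\pi_4(E,C)\to H_4(E,C)$ is onto. Therefore $\pi_3(C)\to H_3(Z)$ is onto.

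\emph{Signatures.} Let $\zeta=e^{2\pi ij/d}$ be a prime power root. As $C\to E$ is 3-connected, $H_i(C;\zeta)$ vanishes for $i\leq2$, and by duality for $i\geq4$. Thus
\[
b_3(C;\zeta)=-\chi(C)=b_2(M)+b_3(X)-2b_2(X)+2k .
\]
Attaching the acyclic manifold $S(B)$ does not affect the twisted signature, and neither do surgeries over $E$ in the interior. So $|\sigma(C;\zeta)|=|s(d-2j)|$ by Lemma~\ref{signature}. Condition~(iv) now says precisely that
\[
b_3(C;\zeta)-|\sigma(C;\zeta)|\geq2k .
\]

Proposition~\ref{maintool} produces a manifold $Z'\supset D(M)$ with the same data and the same third Betti number as $X$. The class $dx$ is dual to $M$ in $Z$, since $L$ has a section vanishing transversally along $M$. The same then holds in $Z'$. By the theorem of Wall and Jupp, $Z'$ is diffeomorphic to $X$, compatibly with the identification of second cohomology groups. This gives the desired embedding.
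\end{proof}

In large degrees, condition~(iv) is usually automatic. Indeed,
\begin{equation}\label{slope}
\begin{split}
s'(u)&=\tfrac13\,p_1(X)x-\tfrac12\,(d^2-u^2)\,x^3,\\
s(d-2)-s(d)&=(2d-\tfrac43)\,x^3-\tfrac23\,p_1(X)x .
\end{split}
\end{equation}
Suppose that $x^3>0$ and that $d$ is large. Then the odd function $s$ decreases on the interval $[2-d,d-2]$, and
\[
|s(d-2j)|\leq|s(d-2)|\leq|s(d)|-2b_2(X)
\]
for $0<j<d$. As $b_2(M)\geq|\sigma(M)|$, condition~(iii) implies~(iv). This leads to an exact answer for ample classes on projective threefolds.

\begin{corollary}\label{threefolds}
Let $X$ be a simply connected smooth complex projective threefold with torsion-free homology, and let $x$ be a primitive ample class. Let $d$ be sufficiently large, with $dx\not\equiv w_2(X)$ modulo $2$. Among the smooth simply connected 4-manifolds $M\subset X$ dual to $dx$ for which $H_2(M)\to H_2(X)$ is onto, the least second Betti number is
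\[
|s(d)|+4h^{2,0}(X)+2 .
\]
\end{corollary}
This is asymptotic to $d^3x^3/3$, whereas a smooth divisor in the class $dx$ has $b_2\sim d^3x^3$.
\begin{proof}
Let $S$ be the group $H^2(X)$ with the form $(y,y')\mapsto dxyy'$. By the Hodge--Riemann relations, $S$ is non-degenerate, of positive index $2h^{2,0}+1$. So $b_2^+(M)\geq2h^{2,0}+1$. Since $\sigma(M)=s(d)<0$, this is the lower bound.

Let $V$ be a smooth divisor in the class $dx$. By the Lefschetz theorem, $S$ is a primitive sublattice of the unimodular lattice $H^2(V)$. It contains a characteristic element, so its orthogonal complement $S^\perp$ is even. The discriminant group of $S^\perp$ is generated by $b_2(X)$ elements. An even indefinite lattice splits off a hyperbolic plane if its rank exceeds the number of generators of its discriminant group by at least three~\cite[Corollary~1.13.5]{Ni}. As $|s(d)|$ is large, we can therefore remove hyperbolic planes from $S^\perp$ until it is negative definite.

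What remains of $H^2(V)$ is a unimodular lattice of signature $s(d)$ and positive index $2h^{2,0}+1$, which contains $S$ primitively. The class $w_2(X)+dx$ is still characteristic, and it is non-zero modulo $2$. So the lattice is odd and indefinite, and hence is the intersection form of a connected sum $M$ of copies of $\CP^2$ and $\overline{\CP}{}^2$. Theorem~\ref{T3} applies to $M$.
\end{proof}

\section{Submanifolds of projective space}
\label{sec4}
We now specialise to $X=\CP^3$ with the hyperplane class $x$, where no assumption on the size of $d$ is needed. Here $x^3=1$, $p_1(X)x=4$ and $w_2(X)=0$, so that $s(d)=\sigma_d$. A map $\varphi$ is determined by the class $h=\varphi(x)$, and it is split injective if and only if $h$ is primitive. We write $U$ for the hyperbolic plane.

\begin{proof}[Proof of Theorem~\ref{T1}]
Suppose that $M$ is embedded with degree $d$. By Lemma~\ref{signature}, we have $\sigma(M)=\sigma_d$, and the restriction $h$ of $x$ satisfies $h^2=d$ and $w_2(M)\equiv dh$. Hence $b_2^+(M)\geq1$. If $d$ is even, then $M$ is spin. If $d$ is odd, then $h^2$ is odd, and $M$ is not spin.

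For the converse, we first find a primitive class $h\in H^2(M)$ with $h^2=d$ and $w_2(M)\equiv dh$, using the classification of indefinite unimodular forms.
\begin{itemize}
\item If $d$ is even, the intersection form is even and indefinite. So it has a summand $U$, in which we take $h=(1,d/2)$.
\item If $d=1$, the form is $\langle1\rangle\oplus (b_2^+-1)U$, and we let $h$ generate the first summand.
\item If $d\geq3$ is odd, the form is $\langle1\rangle\oplus n\langle-1\rangle\oplus(b_2^+-1)U$, where $n=1-\sigma_d\geq6$. The integer $d-\sigma_d=d(d^2-1)/3$ is divisible by eight; call it $8m$. The vector
\[
h=(2m+1;\,2m-1,1,\dots,1)\in\langle1\rangle\oplus n\langle-1\rangle
\]
is primitive and characteristic, and $h^2=8m-(n-1)=d$.
\end{itemize}
Thus conditions (i)--(iii) of Theorem~\ref{T3} hold. Condition~(iv) is empty for $d=1$. For $d\geq2$, it follows from~\eqref{slope} that $s$ decreases on $[2-d,d-2]$, and that $s(d-2)=\sigma_d+2d-4\leq 0$. Hence, for $0<j<d$,
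\begin{equation}\label{room}
|s(d-2j)|\leq|\sigma_d|-(2d-4)\leq|\sigma_d|=b_2(M)-2b_2^+(M)\leq b_2(M)-2 .
\end{equation}
This is condition~(iv), and Theorem~\ref{T3} provides the embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
(a) Every smooth 4-manifold of degree $d\geq 2$ has $b_2=|\sigma_d|+2b_2^+\geq|\sigma_d|+2$. For odd $d\geq3$, Theorem~\ref{T1} shows that this value is attained by $\CP^2$ blown up at $1+|\sigma_d|$ points.

(b) Let $d\geq4$ be even. Then $|\sigma_d|=16n$ for a positive integer $n$. By Theorem~\ref{T1}, $\beta(d)$ is the least second Betti number of a closed simply connected smooth spin 4-manifold with signature $-16n$ and $b_2^+\geq1$. The connected sum of $n$ K3 surfaces gives $\beta(d)\leq22n$. Furuta~\cite{Fu} proved that $b_2\geq\frac54|\sigma|+2$ for all closed smooth spin 4-manifolds with indefinite intersection form, and so $\beta(d)\geq20n+2$. These are the two bounds. If the $11/8$-conjecture is true, then $\beta(d)=22n$.

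Suppose instead that $Y$ is a counterexample, oriented so that $\sigma(Y)=-16m<0$. Then $b_2(Y)<22m$. Whenever $n>m$, the connected sum of $Y$ with $n-m$ K3 surfaces embeds with degree $d$, and shows that $\beta(d)<22n$.

(c) A locally flat submanifold of codimension two in a 6-manifold has a normal vector bundle~\cite{KS1}. So the equations $\sigma=\sigma_d$ and $h^2=d$ remain valid, and with them the bound $b_2\geq|\sigma_d|+2$. For odd $d$ this bound is attained by~(a), and for $d=2$ by the quadric.

Let $d\geq4$ be even, and $|\sigma_d|=16n$. By Freedman's classification~\cite{Fr2}, there is a closed simply connected topological 4-manifold $M$ with intersection form $2n(-E_8)\oplus U$, and
\[
M'=M\,\#\,(3n-1)(S^2\times S^2)
\]
is homeomorphic to the connected sum of $n$ K3 surfaces. Give $M'$ this smooth structure, and let $h=(1,d/2)\in U$. Let $B'$ be the trace of the $3n-1$ surgeries that lead from $M'$ back to $M$. The class $h$ extends over $B'$.

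Since $B'$ arises from $M'\times[0,1]$ by attaching 3-handles, $H^i(B',M';\Z/2)$ vanishes for $i\neq3$. Therefore the spin structure of $M'$ extends over $B'$, and so does the reduction of its stable tangent microbundle to a vector bundle. This induces compatible reductions on the manifolds $S(M)$, $S(B')$, $D(M)$ and $D(B')$, all of which have dimension at least five. By the smoothing theory of Kirby and Siebenmann~\cite{KS2}, they carry compatible smooth structures, extending those of the bundles over $M'$.

Now glue $B'$ to a smooth bordism from $V_d$ to $M'$ given by Lemma~\ref{bordism}, and use the result as $B$ in the sufficiency proof of Theorem~\ref{T3}. That proof needs smooth structures on the disc and circle bundles only, and not on their bases. Condition~(iv) holds for $M$ by~\eqref{room}. We obtain an embedding of $D(M)$ into $\CP^3$. Its zero section is a locally flat copy of $M$ of degree $d$, with $b_2(M)=|\sigma_d|+2$.
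\end{proof}

Table~\ref{table} lists the resulting values in low degrees.

\begin{table}[ht]
\begin{tabular}{l|ccccccccc}
$d$ & 1&2&3&4&5&6&7&8&9\\\hline
$\sigma_d$ & $1$&$0$&$-5$&$-16$&$-35$&$-64$&$-105$&$-160$&$-231$\\
algebraic & 1&2&7&22&53&106&187&302&457\\
smooth & 1&2&7&22&37&$[82,88]$&107&$[202,220]$&233\\
locally flat & 1&2&7&18&37&66&107&162&233
\end{tabular}
\medskip
\caption{\small The least second Betti number of a simply connected 4-manifold of degree $d$ in $\CP^3$, in three categories. The intervals are those of Theorem~\ref{T2}(b); the $11/8$-conjecture predicts their right endpoints.}
\label{table}
\end{table}

\begin{thebibliography}{BFLL}

\bibitem[AS]{AS} M.~F.~Atiyah, I.~M.~Singer: \emph{The index of elliptic operators.~III}, Ann. of Math. \textbf{87} (1968), 546--604.

\bibitem[BBL]{BBL} S.~Baader, I.~Banfield, L.~Lewark: \emph{Untwisting 3-strand torus knots}, Bull. Lond. Math. Soc. \textbf{52} (2020), 429--436.

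\bibitem[BFLL]{BFLL} S.~Baader, P.~Feller, L.~Lewark, L.~Liechti: \emph{On the topological 4-genus of torus knots}, Trans. Amer. Math. Soc. \textbf{370} (2018), 2639--2656.

\bibitem[CS1]{CS1} S.~E.~Cappell, J.~L.~Shaneson: \emph{The codimension two placement problem and homology equivalent manifolds}, Ann. of Math. \textbf{99} (1974), 277--348.

\bibitem[CS2]{CS2} S.~E.~Cappell, J.~L.~Shaneson: \emph{Imbeddings and immersions of four-dimensional manifolds in $\mathbb{R}^6$}, in: Geometric topology (Athens, Ga., 1977), Academic Press, 1979, 301--303.

\bibitem[Fr1]{Fr1} M.~H.~Freedman: \emph{Surgery on codimension 2 submanifolds}, Mem. Amer. Math. Soc. \textbf{12} (1977), no.~191.

\bibitem[Fr2]{Fr2} M.~H.~Freedman: \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[Fu]{Fu} M.~Furuta: \emph{Monopole equation and the $\frac{11}{8}$-conjecture}, Math. Res. Lett. \textbf{8} (2001), 279--291.

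\bibitem[HK]{HK} I.~Hambleton, M.~Kreck: \emph{Cancellation of hyperbolic forms and topological four-manifolds}, J. Reine Angew. Math. \textbf{443} (1993), 21--47.

\bibitem[Ju]{Ju} P.~E.~Jupp: \emph{Classification of certain 6-manifolds}, Proc. Cambridge Philos. Soc. \textbf{73} (1973), 293--300.

\bibitem[KS1]{KS1} R.~C.~Kirby, L.~C.~Siebenmann: \emph{Normal bundles for codimension 2 locally flat imbeddings}, Lecture Notes in Math. \textbf{438}, Springer, 1975, 310--324.

\bibitem[KS2]{KS2} R.~C.~Kirby, L.~C.~Siebenmann: \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies \textbf{88}, Princeton University Press, 1977.

\bibitem[Kr]{Kr} M.~Kreck: \emph{Surgery and duality}, Ann. of Math. \textbf{149} (1999), 707--754.

\bibitem[KM]{KM} P.~B.~Kronheimer, T.~S.~Mrowka: \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. \textbf{1} (1994), 797--808.

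\bibitem[LW]{LW} R.~Lee, D.~M.~Wilczy\'nski: \emph{Representing homology classes by locally flat surfaces of minimum genus}, Amer. J. Math. \textbf{119} (1997), 1119--1137.

\bibitem[Ma]{Ma} Y.~Matsumoto: \emph{Knot cobordism groups and surgery in codimension two}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{20} (1973), 253--317.

\bibitem[Ni]{Ni} V.~V.~Nikulin: \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR-Izv. \textbf{14} (1980), 103--167.

\bibitem[Ro]{Ro} V.~A.~Rokhlin: \emph{Two-dimensional submanifolds of four-dimensional manifolds}, Funct. Anal. Appl. \textbf{5} (1971), 39--48.

\bibitem[RSS]{RSS} D.~Ruberman, M.~Slapar, S.~Strle: \emph{On the Thom conjecture in $\CP^3$}, arXiv:2109.05089.

\bibitem[Ru]{Ru} L.~Rudolph: \emph{Some topologically locally-flat surfaces in the complex projective plane}, Comment. Math. Helv. \textbf{59} (1984), 592--599.

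\bibitem[Sc]{Sc} W.~Scharlau: \emph{Quadratic and Hermitian forms}, Grundlehren Math. Wiss. \textbf{270}, Springer, 1985.

\bibitem[TW]{TW} E.~Thomas, J.~Wood: \emph{On manifolds representing homology classes in codimension 2}, Invent. Math. \textbf{25} (1974), 63--89.

\bibitem[Wa1]{Wa1} C.~T.~C.~Wall: \emph{Classification problems in differential topology.~V. On certain 6-manifolds}, Invent. Math. \textbf{1} (1966), 355--374.

\bibitem[Wa2]{Wa2} C.~T.~C.~Wall: \emph{Surgery on compact manifolds}, Academic Press, 1970.

\end{thebibliography}
\end{document}
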